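\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,centering]{geometry}
\usepackage{lmodern,amsmath,amssymb,enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{label={\upshape(\arabic*)},topsep=.7ex,leftmargin=*}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem*{terminology}{Terminology}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbf P}
\newcommand{\A}{\mathbf A}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\CC}{\mathbf C}
\newcommand{\OO}{\mathcal O}
\newcommand{\p}{\mathfrak p}
\newcommand{\hD}{\widehat\Delta}
\newcommand{\hO}{\widehat{\mathcal O}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Km}{Km}
\DeclareMathOperator{\Lie}{Lie}
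\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ord}{ord}
\title[Weak approximation on the Fermat quartic]
{Weak approximation on the Fermat quartic\\ and on an Enriques surface over $\QQ(i)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the quartic surface $X_0^4+X_1^4=X_2^4+X_3^4$ satisfies
weak approximation over $\QQ(i)$, and we give an Enriques surface over
the same field whose rational points are dense in its nonempty
Brauer--Manin set.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

This paper concerns the adelic closure of the rational points on
surfaces of Kodaira dimension zero. For a smooth projective variety $X$
over a number field $k$, global reciprocity gives
\[
 \overline{X(k)}\subseteq X(\A_k)^{\Br}\subseteq X(\A_k)=\prod_vX(k_v),
\]
where the middle term is the Brauer--Manin set. The variety satisfies
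weak approximation if $X(k)$ is dense in $X(\A_k)$. It satisfies weak
weak approximation if density holds after finitely many places have been
omitted. For K3 surfaces, the first inclusion is expected to be an
equality.

\begin{conj}[Skorobogatov, \cite{Sko}]
If $X$ is a K3 surface over a number field $k$, then $X(k)$ is dense in
$X(\A_k)^{\Br}$.
\end{conj}

Diagonal quartics are the standard test case. The oldest example is
Euler's equation
\begin{equation}\label{eq:fermat}
 V:\quad X_0^4+X_1^4=X_2^4+X_3^4\quad\subset\PP^3,
\end{equation}
a form of the Fermat quartic. Swinnerton-Dyer proves that $V(\QQ)$ is
dense in the real locus \cite{SD68}, and Logan, McKinnon and van Luijk
extend this to a family of diagonal quartics \cite{LMvL}.
Swinnerton-Dyer also obtains $2$-adic density on certain diagonal
quartics \cite{SD13}. Corvaja and Zannier prove that $V$ has the Hilbert
property \cite{CZ}, which is a necessary condition for weak weak
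approximation. On Kummer surfaces, density at a given prime is studied
by Pannekoek \cite{Pan} and by Konstantinou, Navone and Spencer
\cite{KNS}; the latter find a surface over $\QQ$ whose rational points
are $p$-adically dense for each prime $p$. Valloni shows that the
analogue of the conjecture fails in characteristic two \cite{Val}.

As far as we know, weak weak approximation has not been established for
any diagonal quartic with a rational point, over any number field. We
prove the conjecture for \eqref{eq:fermat} over the Gaussian field.

\begin{thm}\label{thm:fermat}
Let $K=\QQ(i)$. Then $V(K)$ is dense in $\prod_vV(K_v)$, where $v$ runs
through all the places of $K$. Thus $V_K$ satisfies weak approximation.
\end{thm}

The proof uses complex multiplication over the ground field. It does not
decide the corresponding question over $\QQ$, which we leave open.

An Enriques surface with a rational point never satisfies weak weak
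approximation, because it is not simply connected \cite{Har}. Harari and
Skorobogatov construct one whose rational points are not even dense in
the Brauer--Manin set \cite{HS}. We know of no Enriques surface with a
rational point for which $\overline{X(k)}$ has been determined. Our
second theorem determines it in one case.

\begin{thm}\label{thm:enriques}
Let $K=\QQ(i)$, and let $Z$ be the minimal smooth projective model of
\begin{equation}\label{eq:enriques}
 w_1^2=t_1t_2(t_1^2-6t_1+1),\qquad w_2^2=t_1t_2(t_2^2-6t_2+1).
\end{equation}
Then $Z$ is an Enriques surface with a rational point, and
\[
 \overline{Z(K)}=Z(\A_K)^{\Br}=\rho\bigl(Y(\A_K)\bigr),
\]
where $\rho:Y\to Z$ is the K3 cover obtained by adjoining
$\sqrt{t_1t_2}$.
\end{thm}

Both $V_K$ and $Y$ are Kummer surfaces of abelian surfaces isogenous to
$E\times E$, where $E$ is the curve $y^2=x^3-x$. At an odd place, the
local points of each quadratic twist of $E$ form a procyclic
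$\ZZ[i]$-module. A linear substitution therefore moves any local point
onto the image of an elliptic curve. We find automorphisms which carry
these images to exceptional curves. Along an exceptional curve, a point
can be moved at one place without being moved at any place of smaller or
equal norm. This reduces weak approximation to density at the single
place $1+i$, where we use an explicit descent. The passage from
procyclic local groups to density on a Kummer surface is due to
Pannekoek \cite{Pan}. The use of automorphism orbits, and of an
induction over suitably ordered primes, has a precedent in the work on
the Markoff surface in \cite{BGS,MP}. After the preliminaries of
Section~\ref{sec:preliminaries}, we carry out the reduction in
Section~\ref{sec:kummer}. The two theorems are proved in
Sections~\ref{sec:fermat} and~\ref{sec:enriques}.

\begin{terminology}
From now on $K=\QQ(i)$, $\OO=\ZZ[i]$ and $\p=(1+i)$. Finite places are
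identified with prime ideals, and those different from $\p$ are called
odd. We denote the norm, valuation ring and normalized valuation of $v$
by $Nv$, $\OO_v$ and $\ord_v$, and we put $\hO=\prod_v\OO_v$. An
embedding $\overline K\subset\overline K_v$ is fixed for each $v$. The
notation $\alpha\sim\beta$ means that $\alpha/\beta$ is a nonzero square
in the field under discussion. Note that $-1\sim1$ and $2\sim i$, since
$2i=(1+i)^2$. Two curves on a $K$-surface $X$ are called
\emph{equivalent} if they lie in the same orbit of $\Aut_K(X)$.
\end{terminology}

\section{Preliminaries}\label{sec:preliminaries}

Let $B$ be an abelian variety over $K$, let $L\supseteq K$ be a field,
and let $\chi:\Gal(\overline L/L)\to\{\pm1\}$ be a continuous character.
Put
\[
 B(L)^\chi=\{P\in B(\overline L):\sigma P=\chi(\sigma)P
 \text{ for all }\sigma\}.
\]
If $B$ is a surface, its Kummer surface $X=\Km(B)$ is the quotient by
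$\pm1$ of the blow-up of $B$ along $B[2]$. The exceptional curve above
$\tau\in B[2]$ is denoted by $G_\tau$ and identified with
$\PP(\Lie B)$. The complement $X^\circ$ of the exceptional curves
satisfies
\begin{equation}\label{eq:kummer-points}
 X^\circ(L)=\coprod_\chi\bigl(B(L)^\chi\setminus B[2]\bigr)/\pm1.
\end{equation}
Group automorphisms of $B$ and translations by $B(K)[2]$ act on $X$. If
$D\subset B$ is an elliptic curve over $K$, or its translate by a point
of $B(K)[2]$, we write $\overline D\subset X$ for the strict transform
of its image. For $\tau\in D\cap B(K)[2]$, the curves $\overline D$ and
$G_\tau$ have a common $K$-point.

We shall use repeatedly that a birational map between K3 surfaces is an
isomorphism. For a nonconstant function $u$ on a surface, an integral
curve $C$ is called a \emph{$u$-section} if $u|_C$ is defined and
generates $K(C)$ over $K$.

\begin{lem}\label{lem:sections}
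Let $X$ be a K3 surface over $K$, and suppose that $K(X)$ is the
function field of a geometrically integral curve of genus one over
$K(u)$. Then any two $u$-sections are equivalent.
\end{lem}

\begin{proof}
The two curves define $K(u)$-points on the smooth projective model of
the genus one curve. The translation carrying one point to the other is
a birational self-map of $X$ over $K$, hence an automorphism.
\end{proof}

\smallskip
\noindent\textbf{Descent on the curve $E$.}
Put $f(x)=x^3-x$, and let $E$ be the curve $y^2=f(x)$ over $K$. The ring
$\OO$ acts by $i(x,y)=(-x,iy)$, and the induced action on $\Lie E$ is
the natural one. The torsion subgroup of $E(\overline K)$ is isomorphic
to $K/\OO$, so all its finite submodules are cyclic. The addition law
gives, for $(x',y')=(1+i)(x,y)$,
\begin{equation}\label{eq:one-plus-i}
 x'=\frac{x^2-1}{2ix},\qquad x'-1=\frac{(x-i)^2}{2ix},\qquad
 y'=\frac{y(x^2+1)}{2i(1+i)x^2}.
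\end{equation}
Hence $T=(1,0)$ generates the module $E[2]$, and the rational point
$(i,1-i)$ generates $E[\p^3]$.

Let $\chi$ be the character of $L(\sqrt d)/L$. For $e\in\{0,1\}$, the
usual $2$-descent on the twist by $d$ gives homomorphisms
\[
 \delta_e:E(L)^\chi\longrightarrow L^\times/L^{\times2},\qquad
 \delta_e(P)=d\,(x(P)-e),
\]
with $\delta_e(0)=1$ and $\delta_e((e,0))=f'(e)$. The kernel of
$\delta_0$ is $(1+i)E(L)^\chi$; see
\cite[Propositions~X.1.4 and~X.4.9]{Sil1}. In particular
$\delta_0(T)=d$ and $\delta_1(T)=2$. If $P=(x,y)\notin E[2]$, then
$d\sim f(x)$, so
\begin{equation}\label{eq:delta-values}
 \delta_0(P)\sim x^2-1,\qquad \delta_1(P)\sim x(x+1).
\end{equation}
The second formula in \eqref{eq:one-plus-i}, together with a direct
check on $E[\p^3]$, gives
\begin{equation}\label{eq:delta-relation}
 \delta_1((1+i)P)=\delta_0(P).
\end{equation}

\smallskip
\noindent\textbf{Local modules.}
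Let $v$ be finite, and let $M=E(K_v)^\chi$. This is a compact
$\OO$-module, and the formal logarithm identifies an open submodule with
$\OO_v$. Thus $M$ is an $\hO$-module, and
\begin{equation}\label{eq:local-module}
 M\simeq\OO_v\oplus M_{\mathrm{tors}},
\end{equation}
where $M_{\mathrm{tors}}$ is finite and cyclic over $\OO$.

\begin{lem}\label{lem:odd}
If $v$ is odd, every prime in the support of $M_{\mathrm{tors}}$ has
norm less than $Nv$. In particular, $M$ is a cyclic $\hO$-module.
\end{lem}

\begin{proof}
The curve $E$ has good reduction at $v$. By the theory of complex
multiplication, $v$ has a generator $\psi\in\OO$ which reduces to the
Frobenius endomorphism \cite[Chapter~II, \S\S9--10]{Sil2}. On the formal
group, $[\psi](z)=\psi z+\cdots$ is congruent to $z^{Nv}$ modulo $v$.
The nonzero points of $E[v]$ therefore lie in the formal group and have
parameter of valuation $1/(Nv-1)$. As $Nv-1>2$, none of them belongs to
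$M$.

An element of $\OO$ prime to $v$ acts invertibly on the formal group.
Hence reduction is injective on $M_{\mathrm{tors}}$. If $\chi$ is
ramified, an element of inertia acts as $-1$ on $M_{\mathrm{tors}}$ and
trivially on its reduction, so $2M_{\mathrm{tors}}=0$. If $\chi$ is
unramified, then $M_{\mathrm{tors}}$ is killed by $\psi-1$ or by
$\psi+1$. Both lie in $2\OO$, because $E[2]$ is rational. A prime
dividing $\psi\pm1$ is thus either $\p$ or of norm at most
\[
 \tfrac14\bigl(\sqrt{Nv}+1\bigr)^2<Nv.
\]
The two cyclic summands in \eqref{eq:local-module} have disjoint
supports, which proves the last assertion.
\end{proof}

At the even place we have
\begin{equation}\label{eq:units}
 \OO_\p^\times=\mu_4\times(1+\p^3\OO_\p),\qquad
 \OO_\p^{\times2}=\{\pm1\}\times(1+\p^5\OO_\p).
\end{equation}
A basis of $K_\p^\times/K_\p^{\times2}$ consists of $i$, $3+2i$, $5$ and
any element of odd valuation. The class of $i$ contains no element of
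$1+2\OO_\p$.

\begin{lem}\label{lem:even}
Let $M=E(K_\p)^\chi$. Then $M$ is an $\OO_\p$-module and $M/\p M$ has
order four.
\begin{enumerate}
\item If $\chi\ne1$, then $M\simeq\OO_\p\oplus E[2]$.
\item If $\chi=1$, there are a character $\chi'$ of
$\Gal(\overline K/K)$, trivial at $\p$, and points
$P_1,P_2\in E(K)^{\chi'}$ which generate $M$ over $\OO_\p$. Moreover,
the kernel of $\delta_1$ on $M$ is $2M$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the map $x\mapsto x'$ of \eqref{eq:one-plus-i} on
$\PP^1(K_\p)$. It sends $\pm i(1+\p^3\OO_\p)$ into $\pm(1+\p^3\OO_\p)$,
and the latter set into $\p\OO_\p$. If $\ord_\p(x)\ne0$, then
$\ord_\p(x')=-|\ord_\p(x)|-2$. So $(1+i)^nP\to0$ for every $P\in M$.
Consequently $M_{\mathrm{tors}}=E[\p^m]$ with $m\geq2$, and the first
assertions follow from \eqref{eq:local-module}. If $m\geq3$, then $M$
contains the rational point $(i,1-i)$, and $\chi=1$. This proves (1).

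For (2), put
\[
 \xi_1=\frac{2+4i}{6+5i},\qquad \xi_2=\frac{5+2i}{6+5i}.
\]
Then $\xi_1^2+\xi_1\xi_2+\xi_2^2=1$, so $f(\xi_1)=f(\xi_2)$. Let
$P_j=(\xi_j,\sqrt{f(\xi_1)})$. These points lie in $E(K_\p)$, since
\[
 (6+5i)^4f(\xi_1)=2i(-215-840i),\qquad -215-840i\equiv1\pmod 8.
\]
By \eqref{eq:units}, the following relations hold in $K_\p$:
\begin{align*}
 \delta_0(P_1)&\sim2i(17+4i)\sim5,&
 \delta_1(P_1)&\sim19+26i\sim3+2i,\\
 \delta_0(P_2)&\sim i(37-20i)\sim i,&
 \delta_1(P_2)&\sim(1+3i)(6+5i).
\end{align*}
The left column shows that $P_1,P_2$ are independent in $M/\p M$. They
generate $M$ by Nakayama's lemma. The last entry has valuation one, so
the four entries form a basis of $K_\p^\times/K_\p^{\times2}$. All four
lie in $\delta_1(M)$ by \eqref{eq:delta-relation}. Since $M/2M$ has
order $16$, the map $\delta_1$ is injective on it.
\end{proof}

\section{Kummer surfaces}\label{sec:kummer}

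Put $A=E\times E$. Let $\theta:B\to A$ be either the identity or an
isogeny of degree two over $K$, and put $X=\Km(B)$. Note that
$\ker\theta\subset B(K)[2]$. For coprime $a,b\in\OO$, let
$E_{a,b}\subset A$ be the image of $P\mapsto(aP,bP)$, and let $D_{a,b}$
be the identity component of $\theta^{-1}(E_{a,b})$.

\subsection{A profinite action}
Let $\Delta\subset\SL_2(\OO)$ and $\hD\subset\SL_2(\hO)$ be the
principal congruence subgroups of level $2$. By strong approximation for
$\SL_2$, the group $\Delta$ is dense in $\hD$, and
$\SL_2(\hO)=\hD\cdot\SL_2(\OO)$. For odd $v$, the group $\SL_2(\OO_v)$
is a direct factor of $\hD$.

Let $\theta':A\to B$ be the isogeny with $\theta\theta'=2$. An element
$g=1+2m$ of $\Delta$ lifts uniquely to a group automorphism of $B$,
namely
\begin{equation}\label{eq:action}
 gP=P+\theta'(m\,\theta P).
\end{equation}
For finite $v$, the same formula defines a continuous action of $\hD$ on
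each $B(K_v)^\chi$, since $\theta P$ is a pair of elements of the
$\hO$-module $E(K_v)^\chi$. By \eqref{eq:kummer-points}, this gives an
action on $X^\circ(K_v)$. The other points of $X(K_v)$ are pairs
$(\tau,l)$ with $\tau\in B(K_v)[2]$ and $l\in\PP^1(K_v)$, where $\Lie B$
is identified with $\Lie A=K^2$ by $\theta$. We set
$g(\tau,l)=(g\tau,g_vl)$.

We have thus extended the action of $\Delta$ on $X(K_v)$ to $\hD$, in
such a way that every orbit map $g\mapsto gx$ is continuous. It follows
that a closed $\Delta$-stable subset of a finite product of the spaces
$X(K_v)$ is $\hD$-stable.

Let $\mathcal C$ be the collection of the curves $G_\kappa$ and
$\overline{D_{a,b}+\kappa}$, where $\kappa\in\ker\theta$ and $a,b$ are
coprime. It is stable under $\Delta$.

\begin{lem}\label{lem:curves}
Any two members of $\mathcal C$ are joined by a chain in $\mathcal C$
whose consecutive terms have a common $K$-point. If $v$ is odd, then
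every $\hD$-orbit in $X^\circ(K_v)$ meets a member of $\mathcal C$, and
$\bigcup_{C\in\mathcal C}C(K_v)$ is dense in $X(K_v)$.
\end{lem}

\begin{proof}
The curve $\overline{D_{a,b}+\kappa}$ meets $G_\kappa$ in a $K$-point.If $\theta$ has degree two, then $D_{1,0}$ or $D_{0,1}$ contains
$\ker\theta$, for otherwise these two curves would give a section of
$\theta$. This proves the first assertion.

Let $P\in B(K_v)^\chi$. By Lemma~\ref{lem:odd}, we can write
$\theta P=(\alpha Q,\beta Q)$ with $Q\in E(K_v)^\chi$ and
$\alpha,\beta\in\hO$. Since $\hO$ is a product of discrete valuation
rings, we may absorb a common factor into $Q$ and assume that
$(\alpha,\beta)$ is a column of a matrix in $\SL_2(\hO)$. Some $g\in\hD$
then takes it to a coprime pair $(a,b)\in\OO^2$. Therefore
\[
 gP\in\theta^{-1}(E_{a,b})=D_{a,b}+\ker\theta,
\]
which is the second assertion. Finally, the closure of $\bigcup C(K_v)$
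is $\hD$-stable, so it contains the dense subset $X^\circ(K_v)$.
\end{proof}

\subsection{Reduction to the even place}

\begin{prop}\label{prop:criterion}
Suppose that
\begin{enumerate}
\item each curve $\overline{D_{a,b}}$ is equivalent to $G_0$;
\item $X(K)$ is dense in $X(K_\p)$.
\end{enumerate}
Then $X$ satisfies weak approximation.
\end{prop}

\begin{proof}
For a finite set $S$ of finite places, put $X_S=\prod_{w\in S}X(K_w)$.
We start from $S=\{\p\}$ and adjoin the odd places in order of
nondecreasing norm. Assume that $X(K)$ is dense in $X_S$, and let
$v\notin S$ be an odd place with $Nv\geq Nw$ for all $w\in S$. Let $R$
be the closure of $X(K)$ in $X_S\times X(K_v)$. It is stable under
$\Aut_K(X)$ and under $\hD$. For $y\in X_S$, put
\[
 R_y=\{x\in X(K_v):(y,x)\in R\}.
\]

By Lemmas~\ref{lem:odd} and~\ref{lem:even}, no module $E(K_w)^\chi$ with
$w\in S$ has a nonzero $v$-primary part. Formula \eqref{eq:action} shows
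that the factor $\SL_2(\OO_v)$ of $\hD$ acts trivially on $X_S$. It acts
transitively on $G_0(K_v)=\PP^1(K_v)$. Hence $C=G_0$ has the following
property:
\begin{equation}\label{eq:saturation}
 R_y\cap C(K_v)\ne\varnothing\ \Longrightarrow\ C(K_v)\subseteq R_y
 \qquad\text{for every }y\in X_S.
\end{equation}
Since $\gamma R_y=R_{\gamma y}$ for $\gamma\in\Aut_K(X)$, this property
passes to all curves equivalent to $G_0$. By (1) and translation by
$\ker\theta$, it holds for every $C\in\mathcal C$. As $R_y$ is closed,
Lemma~\ref{lem:curves} now gives $R_y=X(K_v)$ whenever $R_y$ meets a
member of $\mathcal C$.

Take $y\in X^\circ(K)$, with image $y_v$ in $X(K_v)$. Then
$y_v\in R_y$. Choose $g\in\hD$ such that $gy_v$ lies on a member of
$\mathcal C$. We obtain $gR_y=R_{gy}=X(K_v)$, and so $R_y=X(K_v)$. These
points $y$ are dense in $X_S$, whence $R=X_S\times X(K_v)$. By
induction, $X(K)$ is dense in every $X_S$.

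It remains to include the complex place. Let $U\subset X_S$ be nonempty
and open. By \eqref{eq:local-module}, only finitely many torsion points
of $E$ have their $x$-coordinate in $K$. We may therefore choose
$y\in X^\circ(K)\cap U$, represented by $P\in B(\overline K)$, such that
$\theta P=(Q_1,Q_2)$ with $Q_2$ of infinite order. For some integer
$N\geq1$, the principal congruence subgroup $\Delta_N\subset\Delta$ of
level $2N$ satisfies $\Delta_Ny\subset U$. It suffices to show that the
closure $F$ of $\Delta_NP$ in $B(\CC)$ is all of $B(\CC)$.

If $Q\in E(\CC)$ has infinite order, then $N\OO Q$ is dense in $E(\CC)$:
the Lie algebra of its closure is a nonzero real subspace of $\CC$
stable under $i$. Applying upper triangular unipotent matrices in
\eqref{eq:action}, we see that $F$ contains $P+\theta'(Q,0)$ for every
$Q\in E(\CC)$. For a dense set of $Q$, the point $Q_1+2Q$ has infinite
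order. For these $Q$, the lower triangular unipotent matrices show that
$F$ contains $P+\theta'(Q,Q')$ for every $Q'\in E(\CC)$. Thus
$F=B(\CC)$.
\end{proof}

\subsection{A pencil of genus one}
Put $Y=\Km(A)$, and write $(x_1,y_1)$ and $(x_2,y_2)$ for the
coordinates on the factors of $A$. Consider the functions
\begin{equation}\label{eq:u-and-h}
 u=\frac{y_1(x_2-1)}{x_1y_2},\qquad h=x_1(x_2-1)
\end{equation}
on $Y$. The first is one of the elliptic parameters of Kuwata and Shioda
\cite{KS}, formed with different points of order two on the two factors.
The field $K(Y)$ is the function field over $K(u)$ of the curve
\[
 \mathcal E:\quad\frac{x_1^2-1}{x_1}=u^2\,\frac{x_2(x_2+1)}{x_2-1}
 \quad\subset\PP^1\times\PP^1.
\]
This is the fibre product of two double covers of $\PP^1$, branched over
$\pm2i$ and over $(3\pm2\sqrt2)u^2$. The four branch points are
distinct, so $\mathcal E$ is smooth, geometrically integral and of genus
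one.

The functions $z_j=-x_j/y_j$ are local coordinates at the origin of $A$,
and $u=(1-x_2^{-1})z_2/z_1$. Hence $u$ restricts to the coordinate
$z_2/z_1$ on $G_0$. As $\theta$ is \'etale, $G_0$ is a $u$-section on
every surface $\Km(B)$ considered above.

\begin{prop}\label{prop:product}
The surface $Y$ satisfies weak approximation.
\end{prop}

\begin{proof}
We apply Proposition~\ref{prop:criterion} with $B=A$. On the diagonal we
have $u=(x-1)/x$, so $\overline{E_{1,1}}$ is a $u$-section. It is
equivalent to $G_0$ by Lemma~\ref{lem:sections}. The group $\SL_2(\OO)$
permutes the curves $E_{a,b}$ transitively, which gives hypothesis (1).

Let $M=E(K_\p)^\chi$. We claim that $E(K)^{\chi'}$ is dense in $M$ for
some global character $\chi'$ restricting to $\chi$. For $\chi=1$, this
is Lemma~\ref{lem:even}(2). For $\chi\ne1$, choose a point $P$ in the
open set $M\setminus(\p M+E[2])$ with $x(P)\in K$. Then $\OO P+E[2]$ is
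dense in $M$ by Lemma~\ref{lem:even}(1), and we take the character of
$K(P)/K$. Hypothesis (2) follows from the claim and
\eqref{eq:kummer-points}.
\end{proof}

\section{The Fermat quartic}\label{sec:fermat}

The function $h$ in \eqref{eq:u-and-h} has even divisor on $A$ and is
not a square in $\overline K(A)$. Adjoining $\sqrt h$ therefore defines
a geometrically connected \'etale double cover $\theta:B\to A$. The
function $(z_1z_2)^2h$ takes the value $1$ at the origin. Thus the two
points above the origin are rational, and either of them makes $\theta$
an isogeny over $K$. At the origin of $B$, the leading term of $\sqrt h$
is $\pm(z_1z_2)^{-1}$, so $\sqrt h$ is invariant under $-1$. Putting
$X=\Km(B)$, we have
\begin{equation}\label{eq:function-field}
 K(X)=K(Y)(\sqrt h).
\end{equation}
By \eqref{eq:delta-relation}, if $P,Q\in E(L)^\chi$ and $h$ is regular
and nonzero at $(P,Q)$, then
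\begin{equation}\label{eq:h-class}
 h(P,Q)\sim\delta_0(P)\delta_1(Q)=\delta_1\bigl((1+i)P+Q\bigr).
\end{equation}

\subsection{The Kummer structure}
Mizukami showed that the Fermat quartic is a Kummer surface over
$\QQ(\zeta_8)$; see the appendix to \cite{ISZ}. We need an isomorphism
over $K$ which respects the pencil $u$. In the coordinates
\[
 p=X_0+X_2,\quad q=i(X_0-X_2),\quad r=X_3+X_1,\quad s=i(X_3-X_1),
\]
the equation of $V$ is
\begin{equation}\label{eq:split-quartic}
 pq(p^2-q^2)=rs(r^2-s^2).
\end{equation}
With $x_1=p/q$ and $x_2=r/s$, it becomes $(s/q)^4=f(x_1)/f(x_2)$. We
embed $K(Y)$ in $K(V)$ by setting $y_1/y_2=(s/q)^2$. Then
\begin{equation}\label{eq:quartic-field}
 K(V)=K(Y)(\sqrt{uh}),\qquad u=\frac{s(r-s)}{pq}.
\end{equation}

\begin{prop}\label{prop:fermat-kummer}
There is a $K$-isomorphism $X\simeq V$ which preserves the function $u$.
On $X$, every curve $\overline{D_{a,b}}$ is equivalent to $G_0$.
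\end{prop}

\begin{proof}
On $\mathcal E$, the divisor of $h$ is $2[(0,1)]-2[(\infty,\infty)]$. By
\eqref{eq:function-field} and \eqref{eq:quartic-field}, the fields
$K(X)$ and $K(V)$ define geometrically connected \'etale double covers
of $\mathcal E$. Each is a twist of the other by the deck involution.
This involution is a translation, so the two genus one curves have the
same Jacobian. The first curve has a $K(u)$-point, given by $G_0$. The
second has one too, since $u=(p-q)/p$ on the line
\[
 \ell_0:\quad p=r,\quad q=s.
\]
The two curves are therefore isomorphic over $K(u)$. This gives the
isomorphism of surfaces, by which we identify $X$ with $V$.

The curves $G_0$ and $\ell_0$ are equivalent by
Lemma~\ref{lem:sections}. In the original coordinates, $\ell_0$ is the
line $X_0=X_3$, $X_1=X_2$. By interchanging $X_2$ and $X_3$ and scaling
the coordinates by $\mu_4$, we see that it is equivalent to each of the
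sixteen lines
\begin{equation}\label{eq:lines}
 X_0=\alpha X_2,\qquad X_3=\beta X_1\qquad(\alpha,\beta\in\mu_4).
\end{equation}
Their union is the locus where the two sides of \eqref{eq:split-quartic}
vanish. By \eqref{eq:quartic-field}, every zero or pole of $u$ on $V$ is
one of these lines. According to \eqref{eq:u-and-h}, the function $u$
has a zero along $\overline{D_{1,0}}$ and a pole along
$\overline{D_{0,1}}$. These two curves are thus equivalent to $G_0$.

On $E_{1,1+i}$, with $x=x_1$, the formulas \eqref{eq:one-plus-i} give
\[
 h=\frac{(x-i)^2}{(1+i)^2},\qquad u=(1+i)\,\frac{x-i}{x+i}.
\]
Hence $\overline{D_{1,1+i}}$ has function field $K(x)$ and is a
$u$-section. It is also equivalent to $G_0$.

Finally, we reduce an arbitrary coprime pair $(a,b)$ to these three
cases. Use the coordinates $(a,b')$ on $\OO^2$, where $b'=(1+i)a+b$. Let
$H\subset\GL_2(\OO)$ be the subgroup which preserves the form $b'$
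modulo $2$. By \eqref{eq:h-class}, applied to the generic point of $A$,
each element of $H$ preserves the square class of $h$ in $K(A)$. It
therefore lifts to a group automorphism of $B$ over $K$.

In these coordinates, $H$ contains $\Delta$ and the maps
\[
 (a,b')\longmapsto(ia,b'),\qquad (a,b')\longmapsto(a+cb',b')
 \quad(c\in\OO).
\]
Using these maps, and multiplying the pair by a unit, we can make
$(a,b')$ congruent modulo $2$ to $(1,1+i)$, $(0,1)$ or $(1,0)$. Two
coprime pairs which are congruent modulo $2$ lie in the same
$\Delta$-orbit. The three classes contain the pairs $(a,b)=(1,0)$,
$(0,1)$ and $(1,1+i)$ respectively, and the proof is complete.
\end{proof}

\subsection{The even place}
In the following lemma, a \emph{global pair} is a pair $(P,R)$ of points
in some $E(K)^{\chi'}$ such that $\delta_1(R)=1$ in
$K^\times/K^{\times2}$.

\begin{lem}\label{lem:pairs}
Let $M=E(K_\p)^\chi$. Every pair $(P,R)\in M^2$ with $\delta_1(R)=1$ is
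a limit in $M^2$ of global pairs.
\end{lem}

\begin{proof}
By \eqref{eq:delta-relation} and the equality $\ker\delta_0=\p M$, we
have
\begin{equation}\label{eq:kernel}
 \p M\cap\ker\delta_1=2M.
\end{equation}
If $R=2R'$ with $R'\in M$, the proof of Proposition~\ref{prop:product}
approximates $P$ and $R'$ by points of a single group $E(K)^{\chi'}$,
which suffices. By Lemma~\ref{lem:even}(2) and \eqref{eq:kernel}, we may
now assume that $\chi\ne1$ and $R\notin\p M$.

Suppose that $R\notin\p M+E[2]$. By \eqref{eq:delta-values},
$x(R)(x(R)+1)$ is a nonzero square in $K_\p$. The conic $w^2=x(x+1)$ is
rational over $K$. After an arbitrarily small change of $R$, we may thus
assume that $x(R)\in K$ and that $x(R)(x(R)+1)$ is a square in $K$. The
subgroup $\OO R+E[2]$ is dense in $M$ by Lemma~\ref{lem:even}(1), and
each of its elements forms a global pair with $R$.

In the remaining case, $R=T+(1+i)Q$ with $Q\in M$. We first determine
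the possible characters $\chi$. Let $d$ represent $\chi$. Since
$\delta_1(T)=2$, we have $\delta_0(Q)\sim i$. Let $\xi$ be the
$x$-coordinate of a point of $Q+\p M$ outside $E[2]$. Then
\[
 \xi^2-1\sim i,\qquad d\sim i\xi.
\]
If $\ord_\p(\xi)\ne0$, the class of $\xi^2-1$ meets $1+2\OO_\p$, which
is impossible. So $\xi=\zeta(1+\epsilon)$ with $\zeta\in\mu_4$ and
$\ord_\p(\epsilon)\geq3$. If $\zeta=\pm i$, then
$\xi^2-1=-2(1+\epsilon+\epsilon^2/2)$. By \eqref{eq:units}, this forces
$\ord_\p(\epsilon)\geq5$ and $d\sim1$, contrary to our assumption. Hence
$\zeta=\pm1$. As $\xi^2-1=\epsilon(2+\epsilon)$ has even valuation, we
get $\ord_\p(\epsilon)\geq4$, so $\xi\sim1$ or $\xi\sim5$. Therefore
\[
 d\sim i\sim210\qquad\text{or}\qquad d\sim5i\sim330.
\]

We work on the corresponding global twist $E(K)^{\chi'}$. It contains
points $U_1,U_2$ with the coordinates listed below, and we define $R_0$
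by the last column.
\[
\begin{array}{c|cc|cc|c}
 d&x(U_1)&x(U_2)&\delta_0(U_1)&\delta_0(U_2)&R_0\\ \hline
 210&6&5/2&35&21&T+iU_1+iU_2\\
 330&6/5&8/3&11&55&T+(1+i)U_1+U_2
\end{array}
\]
By \eqref{eq:delta-values} and \eqref{eq:delta-relation}, the global
class $\delta_1(R_0)$ is represented by $2\cdot30\cdot15=30^2$ in the
first row and by $2\cdot11\cdot22=22^2$ in the second. In $K_\p$ we have
$35\sim21\sim11\sim5$ and $55\sim1$. It follows in both rows that
$\delta_0(R_0-T)=1$ locally, so $R_0\in T+\p M$. By \eqref{eq:kernel},
we can write $R=R_0+2R'$ with $R'\in M$.

Moreover, $\delta_0(U_1)\sim5$ lies outside $\delta_0(E[2])=\{1,d\}$.
Hence $U_1\notin\p M+E[2]$, and $\OO U_1+E[2]$ is dense in $M$.
Approximating $P$ and $R'$ in this subgroup gives global pairs
converging to $(P,R)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fermat}]
By Propositions~\ref{prop:criterion} and~\ref{prop:fermat-kummer}, we
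need only prove that $X(K)$ is dense in $X(K_\p)$. By
\eqref{eq:function-field}, a dense open subset of $X$ is the \'etale
cover $w^2=h$ of an open subset of $Y^\circ$ on which $h$ is invertible.
Consider a $K_\p$-point of this cover. Its image in $Y^\circ$ is
represented by two points $P,Q$ of some $E(K_\p)^\chi$. By
\eqref{eq:h-class}, the point $R=(1+i)P+Q$ satisfies $\delta_1(R)=1$.

Lemma~\ref{lem:pairs} provides global pairs $(P_n,R_n)\to(P,R)$. For
large $n$, the pairs $(P_n,R_n-(1+i)P_n)$ define points of $Y^\circ(K)$
at which $h$ is a nonzero square in $K$, again by \eqref{eq:h-class}.
Both of their lifts to $X$ are rational. With suitable signs of $w$,
these lifts converge to the given point.
\end{proof}

\section{An Enriques surface}\label{sec:enriques}

Consider Lieberman's involution
\[
 \iota(P,Q)=(P+T,\,T-Q)
\]
of $A$. It commutes with $-1$, so it acts on $Y$. Either of the
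equations $\iota(P,Q)=\pm(P,Q)$ would give $T=0$. Thus $\iota$ has no
fixed point on $Y$, and $Z=Y/\iota$ is an Enriques surface. Let
$\rho:Y\to Z$ be the quotient map.

To compute $K(Z)$, put $\xi_j=x_j-1$, so that
$y_j^2=\xi_j(\xi_j^2+3\xi_j+2)$. Translation by $T$ sends $\xi_j$ to
$2/\xi_j$ and changes the sign of $y_j/\xi_j$. Set
\[
 t_j=\xi_j+3+\frac2{\xi_j},\qquad s_j=\xi_j-\frac2{\xi_j},\qquad
 w=\frac{y_1y_2}{\xi_1\xi_2},\qquad g(t)=t^2-6t+1.
\]
Then $K(Y)=K(t_1,t_2,s_1,s_2,w)$, with $s_j^2=g(t_j)$ and $w^2=t_1t_2$.
The involution fixes $t_1,t_2$ and changes the signs of $s_1,s_2,w$.
Hence $K(Z)$ is generated by $t_1,t_2$ and $w_j=ws_j$. These functions
satisfy \eqref{eq:enriques}, and $K(Y)=K(Z)(\sqrt{t_1t_2})$.

For $z\in Z(K_v)$, let $c(z)\in K_v^\times/K_v^{\times2}$ be the class
of the $\mu_2$-torsor $\rho^{-1}(z)$.

\begin{lem}\label{lem:twists}
If $v$ is odd, then $c(z)$ has even valuation. If $v=\p$, then $c(z)$ is
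represented by an element of $1+2\OO_\p$.
\end{lem}

\begin{proof}
The class $c(z)$ is locally constant. We may therefore assume that
$t_1,t_2$ are regular at $z$ and that $t_1t_2g(t_1)g(t_2)$ does not
vanish there. Then
\[
 c(z)\sim t_1t_2\sim g(t_1)\sim g(t_2).
\]
Let $v$ be odd. If both $t_j$ are units, then $t_1t_2$ is a unit. If
some $t_j$ is not a unit, then $g(t_j)$ has even valuation.

Let $v=\p$. If $\ord_\p(t_j-3)\leq1$ for some $j$, then
\[
 g(t_j)\sim1-\frac8{(t_j-3)^2}\in1+2\OO_\p.
\]
Otherwise both $t_j$ lie in $1+2\OO_\p$, and so does their product.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:enriques}]
The set $Z(K)$ contains $\rho(G_0(K))$ and is nonempty.
Proposition~\ref{prop:product} gives
\[
 \rho(Y(\A_K))\subseteq\overline{Z(K)}\subseteq Z(\A_K)^{\Br}.
\]
Conversely, let $(z_v)_v\in Z(\A_K)^{\Br}$. For $a\in K^\times$, the cup
product of $a$ with the class of $\rho$ is an element of $\Br(Z)$ whose
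value at $z_v$ is the Hilbert symbol $(a,c(z_v))_v$. Thus
\[
 \prod_v\bigl(a,c(z_v)\bigr)_v=1\qquad(a\in K^\times).
\]
By Lemma~\ref{lem:twists}, the family $(c(z_v))_v$ is represented by an
id\`ele. In the id\`eles modulo squares, the image of $K^\times$ is its
own orthogonal complement for the Hilbert pairing
\cite[Theorem~I.4.10]{Mil}. Hence some $c\in K^\times$ represents every
$c(z_v)$.

Lemma~\ref{lem:twists} shows that $c$ has even valuation at all finite
places. As $\OO$ is principal, $c\sim1$ or $c\sim i$ in $K$. The second
possibility is excluded by the same lemma at $\p$. Every $z_v$ therefore
lifts to $Y(K_v)$, and $(z_v)_v\in\rho(Y(\A_K))$.
\end{proof}

\begin{thebibliography}{LMvL}

\bibitem[BGS]{BGS}
J.~Bourgain, A.~Gamburd and P.~Sarnak, \emph{Markoff triples and strong
approximation}, C. R. Math. Acad. Sci. Paris \textbf{354} (2016),
131--135.

\bibitem[CZ]{CZ}
P.~Corvaja and U.~Zannier, \emph{On the Hilbert property and the
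fundamental group of algebraic varieties}, Math. Z. \textbf{286} (2017),
579--602.

\bibitem[Har]{Har}
D.~Harari, \emph{Weak approximation and non-abelian fundamental groups},
Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{33} (2000), 467--484.

\bibitem[HS]{HS}
D.~Harari and A.~N.~Skorobogatov, \emph{Non-abelian descent and the
arithmetic of Enriques surfaces}, Int. Math. Res. Not. (2005), no.~52,
3203--3228.

\bibitem[ISZ]{ISZ}
E.~Ieronymou, A.~N.~Skorobogatov and Yu.~G.~Zarhin, \emph{On the Brauer
group of diagonal quartic surfaces}, with an appendix by
P.~Swinnerton-Dyer, J. Lond. Math. Soc. (2) \textbf{83} (2011),
659--672.

\bibitem[KNS]{KNS}
A.~Konstantinou, G.~Navone and H.~Spencer, \emph{On the $p$-adic density
of rational points on split Kummer surfaces}, arXiv:2612.02165.

\bibitem[KS]{KS}
M.~Kuwata and T.~Shioda, \emph{Elliptic parameters and defining
equations for elliptic fibrations on a Kummer surface}, Adv. Stud. Pure
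Math. \textbf{50} (2008), 177--215.

\bibitem[LMvL]{LMvL}
A.~Logan, D.~McKinnon and R.~van Luijk, \emph{Density of rational points
on diagonal quartic surfaces}, Algebra Number Theory \textbf{4} (2010),
1--20.

\bibitem[MP]{MP}
C.~Meiri and D.~Puder, \emph{The Markoff group of transformations in
prime and composite moduli}, with an appendix by D.~Carmon, Duke Math.
J. \textbf{167} (2018), 2679--2720.

\bibitem[Mil]{Mil}
J.~S.~Milne, \emph{Arithmetic duality theorems}, 2nd ed., BookSurge,
2006.

\bibitem[Pan]{Pan}
R.~Pannekoek, \emph{On $p$-adic density of rational points on K3
surfaces}, arXiv:1301.7281.

\bibitem[Sil1]{Sil1}
J.~H.~Silverman, \emph{The arithmetic of elliptic curves}, 2nd ed.,
Grad. Texts in Math. 106, Springer, 2009.

\bibitem[Sil2]{Sil2}
J.~H.~Silverman, \emph{Advanced topics in the arithmetic of elliptic
curves}, Grad. Texts in Math. 151, Springer, 1994.

\bibitem[Sko]{Sko}
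A.~N.~Skorobogatov, \emph{Diagonal quartic surfaces}, in Explicit
methods in number theory, Oberwolfach Report 33/2009.

\bibitem[SD68]{SD68}
H.~P.~F.~Swinnerton-Dyer, \emph{$A^4+B^4=C^4+D^4$ revisited}, J. London
Math. Soc. \textbf{43} (1968), 149--151.

\bibitem[SD13]{SD13}
H.~P.~F.~Swinnerton-Dyer, \emph{Density of rational points on certain
surfaces}, Algebra Number Theory \textbf{7} (2013), 835--851.

\bibitem[Val]{Val}
D.~Valloni, \emph{The Brauer--Manin obstruction to weak approximation on
a constant K3 surface}, arXiv:2611.33908.

\end{thebibliography}

\end{document}
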